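\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,theorem}

\def\P{\mathrm{P}}
\def\NP{\mathrm{NP}}
\def\coNP{\mathrm{coNP}}
\def\PH{\mathrm{PH}}
\def\DP{\mathrm{DP}}
\def\coDP{\mathrm{coDP}}
\def\SAT{\mathrm{SAT}}
\def\PNP{\mathrm{P}^{\mathrm{NP}}}
\def\ZNP{\mathrm{ZPP}^{\mathrm{NP}}}
\def\Ppoly{\mathrm{P/poly}}
\def\Stwo{\mathrm{S}^p_2}
\newcommand{\PQ}[1]{\mathrm{P}^{\mathrm{NP}[#1]}}

\def\Proof{\noindent{\bf Proof}\quad}
\def\QED{\nolinebreak\hspace*{\fill}\ensuremath{\square}\par\medskip}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\title{The strength of a second query to NP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The class $\PQ{k}$ consists of the languages decidable in polynomial
time with $k$ queries to $\SAT$. The {\em two queries problem} asks
what follows from the assumption
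\[
\PQ{1}=\PQ{2}.
\]
Kadin showed that the polynomial hierarchy $\PH$ collapses. The
collapse was lowered to $\Stwo$ by Fortnow, Pavan and Sengupta and to
$\mathrm{ZPP}^{\NP[1]}$ by Chang and Purini, leaving open whether it
reaches $\PQ{1}$, or even $\PNP$. We show that it does: the assumption
holds if and only if $\PH=\PQ{1}$. It therefore also implies that
$\coNP$ is contained in $\NP$ with one bit of advice. By the same
method we show that if $\DP=\coDP$ and $\NP$ has polynomial size
circuits, then $\PH=\DP$.

The proofs rest on an unconditional algorithm which uses an $\NP$
oracle to find either a formula that is hard for a given proof system
or a function that is hard for circuits.
\end{abstract}

\section{Introduction}

The subject of this paper is the class $\PQ{k}$ of languages which can
be decided in polynomial time with at most $k$ queries to an oracle
for $\SAT$. We want to know how much of the polynomial hierarchy is
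brought down by the assumption that a second query never helps,
\begin{equation}\label{two}
\PQ{1}=\PQ{2}.
\end{equation}
This is the {\em two queries problem}, also called the 1-versus-2
queries problem. It goes back to the 1980s, and is on Fortnow's list
of favourite open questions \cite{fortnow}. We first recall the other
classes that will appear.

A language is in $\DP$ if it is the intersection of an $\NP$ language
and a $\coNP$ language \cite{PY}, and in $\coDP$ if it is such a union.
The typical $\DP$ language is the set of pairs of formulas
$(\phi,\psi)$ in which $\phi$ is satisfiable and $\psi$ is not. We have
$\PQ{1}\subseteq\DP\subseteq\PQ{2}$, and $\PQ{1}$ is closed under
complement. So (\ref{two}) implies $\DP=\coDP$, that is, the Boolean
hierarchy over $\NP$ collapses to its second level.

A language is in $\ZNP$ if it is decided by a probabilistic polynomial
time machine with a $\SAT$ oracle which never gives a wrong answer, but
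may give no answer, with probability at most $1/2$. The symmetric
alternation class $\Stwo$ lies between $\PNP$ and $\ZNP$ \cite{cai};
we will not need its definition. A language is in $\NP/1$ if it is
accepted by a nondeterministic polynomial time machine which is given
one bit of advice, depending only on the length of the input.

Our main result is that (\ref{two}) implies
\[
\PH=\PQ{1}.
\]
The converse is trivial. So either a second query adds something to
the first, or no part of the polynomial hierarchy does.

\begin{figure}[t]
\[
\begin{array}{cl}
\P^{\Sigma^p_2[\log]} & \mbox{Kadin \cite{kadin}}\\
\downarrow & \\
\mbox{Boolean hierarchy over $\Sigma^p_2$}
   & \mbox{Chang and Kadin \cite{CK}; also \cite{BCO}}\\
\downarrow & \\
\Stwo & \mbox{Fortnow, Pavan and Sengupta \cite{FPS}}\\
\downarrow & \\
\mathrm{ZPP}^{\NP[1]} & \mbox{Chang and Purini \cite{CP08}}\\
\Downarrow & \\
\PQ{1} & \mbox{Theorem \ref{main}}\\
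\vdots & \\
\NP & \mbox{fails relative to an oracle \cite{BF}}
\end{array}
\]
\caption{Where $\PH$ collapses to if $\PQ{1}=\PQ{2}$.}
\label{picture}
\end{figure}

Figure \ref{picture} places this among the earlier results. Each arrow
marks an improvement of the collapse, and the double arrow is the one
made here.

The top two lines come from Kadin's ``easy-hard'' argument, and need
only a collapse of the Boolean hierarchy. Buhrman and Fortnow
\cite{BF} saw how to get more from (\ref{two}). They proved that it
implies $\PNP=\PQ{1}$ and $\PH=\mathrm{BPP}^{\NP[1]}$, and that at
each input length either unsatisfiable formulas have short refutations
or $\SAT$ has small circuits. Fortnow, Pavan and Sengupta used this
dichotomy to reach $\Stwo$. Their result was refined by Chakaravarthy
and Roy \cite{CR}, and extended to a randomized form of (\ref{two}) by
Tripathi \cite{tripathi}. Chang and Purini then obtained a zero-error
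algorithm with one query, which gives an answer with probability just
under $1/2$.

None of these results puts $\PH$ inside $\PNP$. The difficulty lies at
the lengths where $\SAT$ has small circuits. There a deterministic
machine seems to need a Karp--Lipton collapse to $\PNP$, and to our
knowledge no such collapse is known (see \cite{HV} for recent work).

The bottom line of the figure shows how the first level of the
hierarchy differs from the others. If one query to $\Sigma^p_k$ is as
good as two then $\PH=\Sigma^p_k$, by Hemaspaandra, Hemaspaandra and
Hempel \cite{HHH} for $k>2$ and by \cite{BF} for $k=2$. For $k=1$ this
is known under an extra hardness hypothesis \cite{CP07}, but there is
an oracle relative to which (\ref{two}) holds and $\NP\neq\coNP$
\cite{BF}. Our theorem implies that (\ref{two}) gives
$\coNP\subseteq\NP/1$, so the conclusion for $k=1$ can fail by at most
one bit of advice.

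Our argument resembles one which Cook and Thapen \cite{CT} used to prove
independence results in bounded arithmetic. From a proof of a
replacement axiom they extract an algorithm which answers $m$ questions
after asking only $k<m$. They then run it on instances which they have
manufactured themselves, so that they know the answers, and hide the
real input among these. The answer they get for free solves a hard
problem.

Assumption (\ref{two}) supplies an algorithm of this kind with $m=2$
and $k=1$, and we will run it on the real input together with one
planted formula which we know to be unsatisfiable. Cook and Thapen can
choose their planted instances at random, because their problems are
random self-reducible. For $\SAT$ the planted formula has to be hard in
Kadin's sense, and the question is how to manufacture it. We show that
an attempt to do so by diagonalization either succeeds, or leaves
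behind a function of large circuit complexity. The second outcome turns
out to be as useful as the first, since it removes the randomness at
exactly the lengths that caused the difficulty.

Section 2 sets up the planting argument. Its lemmas are versions of
results of Kadin and of Buhrman and Fortnow, which we prove in the form
we need. Section 3 gives the diagonalization. This is a constructive
form of an argument of Kraj\'{\i}\v{c}ek \cite{krajicek}, and is close
to work of Williams \cite{williams} and of Chen, Lyu and Williams
\cite{CLW}. Section 4 puts the two together to prove the main theorem,
and section 5 applies the same algorithm under the weaker assumption
$\DP=\coDP$.

\section{Planting a formula with a known answer}

Formulas are propositional and may contain the constants $\top$ and
$\bot$. They are coded so that replacing a variable by a constant never
increases the length $|\phi|$. We use Cook's theorem in the following
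form: given an $\NP$ statement about a string $a$, we can compute from
$a$ in polynomial time a formula which is satisfiable exactly when the
statement is true.

A {\em reversal} is a pair of polynomial time functions $\alpha,\beta$,
taking pairs of formulas to formulas, such that for all $\phi$ and
$\psi$,
\begin{equation}\label{rev}
\phi\in\SAT \mbox{ and } \psi\notin\SAT
\quad\Longleftrightarrow\quad
\alpha(\phi,\psi)\in\SAT \mbox{ or } \beta(\phi,\psi)\notin\SAT.
\end{equation}
It is a {\em one-query} reversal if, for every $\phi$ and $\psi$, either
$\alpha(\phi,\psi)$ is literally the formula $\bot$ or
$\beta(\phi,\psi)$ is literally the formula $\top$.

\begin{lemma}\label{exists}
If $\DP=\coDP$ then there is a reversal. If $\DP\subseteq\PQ{1}$ then
there is a one-query reversal.
\end{lemma}

\Proof
The left hand side of (\ref{rev}) defines a $\DP$ language. If this is
the union of an $\NP$ language and a $\coNP$ language, Cook's theorem
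gives $\alpha$ and $\beta$.

Suppose that it is decided by a machine which makes one query $\tau$.
By running the machine with both possible replies we find out, in
polynomial time, whether it accepts only on ``yes'', only on ``no'',
on both or on neither. In these four cases let $(\alpha,\beta)$ be
respectively $(\tau,\top)$, $(\bot,\tau)$, $(\bot,\bot)$ and
$(\bot,\top)$.
\QED

For the rest of this section fix a reversal. Say that $\psi$ is
{\em $\ell$-easy} if $\alpha(\phi,\psi)\in\SAT$ for some $\phi$ with
$|\phi|\le\ell$. This is an $\NP$ property of $(\psi,1^\ell)$, and by
(\ref{rev}) it implies that $\psi$ is unsatisfiable. Say that $\psi$ is
{\em $\ell$-hard} if it is unsatisfiable and not $\ell$-easy. We put no
bound on the length of $\psi$ itself. This matters, because the hard
formulas we construct will be longer than $\ell$.

Planting a hard formula beside $\phi$ turns the unsatisfiability of
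$\phi$ into an $\NP$ statement. This observation is due to Kadin
\cite{kadin}.

\begin{lemma}\label{plant}
If $\psi$ is $\ell$-hard and $|\phi|\le\ell$, then $\phi\notin\SAT$ if
and only if $\beta(\phi,\psi)\in\SAT$.
\end{lemma}

\Proof
Both $\psi$ and $\alpha(\phi,\psi)$ are unsatisfiable. So (\ref{rev})
says that $\phi\in\SAT$ if and only if $\beta(\phi,\psi)\notin\SAT$.
\QED

Our first use of this is to reduce the number of queries in a $\PNP$
computation. The second statement below is from \cite{BF}.

\begin{lemma}\label{pnp}
If there is a reversal then $\PNP=\DP$. Hence if $\DP\subseteq\PQ{1}$
then $\PNP=\PQ{1}$.
\end{lemma}

\Proof
Let $L$ be decided by a polynomial time machine $M$ with a $\SAT$
oracle. We may assume that on input $x$, whatever replies it gets, $M$
asks about exactly $q$ formulas, each of length at most $\ell$, where
$q$ and $\ell$ are polynomials in $|x|$. Call a reply {\em confirmed}
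if it is ``yes'' to a satisfiable formula or ``no'' to an $\ell$-easy
formula. Confirmed replies are correct.

For $0\le i\le q$ consider the following $\NP$ statements about
$(x,i)$.
\begin{itemize}
\item[$A_i$:] There is a computation of $M$ on $x$ whose first $i$
replies are confirmed.
\item[$B_i$:] There is an accepting computation of $M$ on $x$ whose
first $i$ replies are confirmed, and in which every later reply is
either ``yes'' to a satisfiable formula, or ``no'' to a formula $\phi$
with $\beta(\phi,\psi)\in\SAT$, where $\psi$ is query number $i+1$.
\end{itemize}
Let $A_{q+1}$ be false. Then $A_0$ is true, $A_{i+1}$ implies $A_i$,
and $B_i$ implies $A_i$. Let $j$ be the largest index for which $A_j$
is true.

If $j<q$, then query number $j+1$ of the correct computation is neither
satisfiable nor $\ell$-easy, so it is $\ell$-hard. By Lemma
\ref{plant}, the later replies allowed by $B_j$ are then exactly the
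correct ones. So $B_j$ is true if and only if $x\in L$, and this is
also clear if $j=q$. It follows that $x\in L$ if and only if, for some
$i\le q$, $B_i$ is true and $A_{i+1}$ is false.

Let $\phi_i$ and $\psi_i$ be the formulas which Cook's theorem gives
for $B_i$ and $A_{i+1}$. By (\ref{rev}), $x\in L$ if and only if some
$\alpha(\phi_i,\psi_i)$ is satisfiable or some $\beta(\phi_i,\psi_i)$
is unsatisfiable. There are only polynomially many values of $i$, so
the first condition is in $\NP$ and the second is in $\coNP$. Thus
$\PNP\subseteq\coDP$. Since $\PNP$ is closed under complement and
contains $\DP$, it equals $\DP$. The second statement now follows from
Lemma \ref{exists}.
\QED

Our second use of planting is the dichotomy of Buhrman and Fortnow
\cite{BF}. Here we need the reversal to make only one query.

\begin{lemma}\label{dich}
Suppose there is a one-query reversal. Then there are a constant $c$
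and an $\NP$ property of pairs $(\chi,1^\ell)$, which we write as
``$\chi$ is $\ell$-refutable'', such that every $\ell$-refutable formula
is unsatisfiable, and for each $\ell\ge2$ at least one of the following
holds.
\begin{itemize}
\item[(a)] Every unsatisfiable formula of length at most $\ell$ is
$\ell$-refutable.
\item[(b)] There is a circuit of size at most $\ell^c$ which decides
$\SAT$ on all inputs of length at most $\ell$.
\end{itemize}
\end{lemma}

\Proof
Let $\lambda$ be a polynomial in $\ell$ which bounds the length of the
disjunction of two formulas of length at most $\ell$. Call $\psi$
{\em nearly easy} if either it has no variables and is false, or the two
formulas obtained by replacing its first variable with $\top$ and with
$\bot$ are both $\lambda$-easy. This is an $\NP$ property, and it
implies that $\psi$ is unsatisfiable.

Call $\chi$ {\em $\ell$-refutable} if either it is $\lambda$-easy, or
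there are formulas $\theta$ and $\psi$ of length at most $\ell$ such
that
\[
\psi \mbox{ is nearly easy,}\qquad
\alpha(\theta\vee\chi,\psi)=\bot,\qquad
\beta(\theta\vee\chi,\psi)\in\SAT.
\]
This is again an $\NP$ property. In the second case the right hand side
of (\ref{rev}) is false for the pair $(\theta\vee\chi,\psi)$, and $\psi$
is unsatisfiable, so $\theta\vee\chi$ is unsatisfiable. Thus in both
cases $\chi$ is unsatisfiable.

Suppose that (a) fails, and fix an unsatisfiable $\chi$ of length at
most $\ell$ which is not $\ell$-refutable. In particular $\chi$ is
$\lambda$-hard. Among the $\lambda$-hard formulas of length at most
$\ell$, fix one, $\psi$, with as few variables as possible. If $\psi$
has a variable, then substituting a constant for it gives an
unsatisfiable formula of length at most $\ell$ with fewer variables,
which must be $\lambda$-easy. So $\psi$ is nearly easy.

We claim that for every formula $\theta$ of length at most $\ell$,
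\[
\theta\in\SAT \quad\Longleftrightarrow\quad
\alpha(\theta\vee\chi,\psi)=\bot.
\]
Suppose $\alpha(\theta\vee\chi,\psi)=\bot$. Since $\chi$ is not
$\ell$-refutable, $\beta(\theta\vee\chi,\psi)$ is unsatisfiable. By
(\ref{rev}) the formula $\theta\vee\chi$ is satisfiable, and hence so is
$\theta$. Suppose instead that $\alpha(\theta\vee\chi,\psi)$ is not the
formula $\bot$. Then $\beta(\theta\vee\chi,\psi)=\top$, because the
reversal makes one query. Since $\psi$ is $\lambda$-hard, Lemma
\ref{plant} shows that $\theta\vee\chi$ is unsatisfiable, and hence so
is $\theta$.

The right hand side of the claim can be tested in time polynomial in
$\ell$, given $\chi$ and $\psi$. Building these two formulas into a
circuit gives (b).
\QED

If we could find an $\ell$-hard formula using only an $\NP$ oracle, then
Lemma \ref{plant} would let us remove a quantifier from any
$\Sigma^p_2$ statement. The oracle can recognize a hard formula, but
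searching for one is itself a $\Sigma^p_2$ problem, and at some lengths
there may be none to find. We get round this in the next section.

\section{Hard formulas and hard functions}

Nothing in this section depends on any assumption. By a {\em refutation
system} we mean an $\NP$ predicate $R(\psi,1^\ell)$ which holds only if
$\psi$ is unsatisfiable. Our example is ``$\psi$ is $\ell$-easy''.

We will write down a formula $G$ saying, in effect, ``I have a
refutation, and the computation which checks it has a small
description which is provably correct.'' As in G\"odel's theorem, $G$ is
unsatisfiable. So one of the three things it asks for is missing: the
refutation, the description or the proof of correctness. An $\NP$ oracle
can tell us which.

The use of a G\"odel sentence about proofs described by small circuits
comes from Kraj\'{\i}\v{c}ek \cite{krajicek}. He showed in this way that
if $\NP=\coNP$ and there is a p-optimal proof system, then $\mathrm{E}$
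contains a function of exponential circuit complexity. Williams
\cite{williams} obtains lower bounds by checking a compressed witness
with a fast algorithm for unsatisfiability, and Chen, Lyu and Williams
\cite{CLW} use an $\NP$ oracle to make that argument work at every
length. Our version makes no assumption about the refutation system,
and returns a formula on which it fails if no hard function is found.

\begin{theo}\label{winwin}
For every refutation system $R$ there is a polynomial time algorithm
with a $\SAT$ oracle which, given $1^\ell$ and $1^s$, outputs either
\begin{itemize}
\item[(i)] an unsatisfiable formula $\psi$ for which $R(\psi,1^\ell)$ is
false, or
\item[(ii)] the truth table of a Boolean function which has no circuit
of size at most $s$.
\end{itemize}
\end{theo}

\Proof
Fix a polynomial time predicate $V$ such that $R(\psi,1^\ell)$ holds if
and only if $V(\psi,1^\ell,w)$ holds for some binary string $w$. We
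take $V$ to be false whenever $w$ is longer than a fixed polynomial in
$|\psi|+\ell$.

Our Turing machines are deterministic and have one tape, infinite to
the right. They start and halt with the head on the first cell, and
after halting their configuration does not change. We choose the coding
of machines so that, for the machine with code $e$, the contents of a
cell (a tape symbol, together with the state if the head is there) can
be written in $|e|$ bits.

Let $a$ be a string coding a tuple $(e,1^t,1^\ell,1^s)$. An
{\em accepting tableau for $a$} is a $2^t\times2^t$ array of cells whose
rows are the successive configurations of machine $e$ on an input
$a\#w$, for some binary string $w$, and whose last row is accepting.
We identify an array with the Boolean function on
$2t+\lceil\log|e|\rceil$ variables which maps $(i,j,k)$ to bit $k$ of
cell $(i,j)$, ignoring its values for $k\ge|e|$. So it makes sense to
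say that a circuit $\Gamma$ {\em describes} an array.

An array is an accepting tableau for $a$ exactly when it meets these
conditions.
\begin{itemize}
\item The first row begins with $a\#$, with the head on the first cell
in the initial state. Its other cells contain $0$, $1$ or a blank, and
the cell after a blank is blank.
\item Each cell of a later row is obtained from the (at most three)
adjacent cells of the previous row by the rules of machine $e$.
\item The first cell of the last row contains the accepting state.
\end{itemize}
If they fail, then they fail on some set of at most four cells. The
positions of these cells can be guessed, and their contents found by
evaluating $\Gamma$. So ``$\Gamma$ does not describe an accepting
tableau for $a$'' is an $\NP$ statement about $(a,\Gamma)$. By Cook's
theorem we can compute, in time polynomial in $|a|+|\Gamma|$, a formula
$B(a,\Gamma)$ such that
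\begin{equation}\label{B}
B(a,\Gamma)\notin\SAT \quad\Longleftrightarrow\quad
\Gamma \mbox{ describes an accepting tableau for } a.
\end{equation}
Applying Cook's theorem again, we can compute in time polynomial in
$|a|$ a formula $G(a)$ such that
\begin{equation}\label{G}
G(a)\in\SAT \quad\Longleftrightarrow\quad
R(B(a,\Gamma),1^\ell) \mbox{ for some $\Gamma$ of size at most } s.
\end{equation}
The polynomials here do not depend on $e$ or $t$, since these are part
of $a$.

Let $U$ be a polynomial time machine which, on input $a\#w$, computes
$G(a)$ and accepts if and only if $V(G(a),1^\ell,w)$ holds. There is a
constant $d$ such that, whenever $U$ accepts $a\#w$, both the length of
this input and the number of steps are at most $|a|^d$.

Now let $\ell$ and $s$ be given. Take $e$ to be the code of $U$, and
take the least $t$ for which the string $a$ coding
$(e,1^t,1^\ell,1^s)$ satisfies $2^t>|a|^d$. Since $|a|=O(t+\ell+s)$,
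the number $2^t$ is bounded by a polynomial in $\ell+s$. Write $G$ for
$G(a)$.

We claim that $G$ is unsatisfiable. Otherwise, by (\ref{G}), there is a
circuit $\Gamma$ with $R(B(a,\Gamma),1^\ell)$. Then $B(a,\Gamma)$ is
unsatisfiable, so by (\ref{B}) there is an accepting tableau for $a$.
This means that $U$ accepts $a\#w$ for some $w$. Hence $R(G,1^\ell)$
holds, and $G$ is unsatisfiable after all.

The algorithm has three stages.
\begin{enumerate}
\item Ask the oracle whether $R(G,1^\ell)$ holds. If not, output $G$.
This is an output of type (i).
\item Otherwise use the oracle to find, bit by bit, a string $w$ with
$V(G,1^\ell,w)$. Run $U$ on $a\#w$. By the choice of $t$ this gives an
accepting tableau for $a$. Write it out as a truth table $y$, which has
polynomial length. Ask the oracle whether $y$ has a circuit of size at
most $s$. If not, output $y$. This is an output of type (ii).
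\item Otherwise use the oracle to find such a circuit $\Gamma$, and
output $B(a,\Gamma)$.
\end{enumerate}
In stage 3 the formula $B(a,\Gamma)$ is unsatisfiable, by (\ref{B}). If
$R(B(a,\Gamma),1^\ell)$ held then $G$ would be satisfiable, by
(\ref{G}), contrary to the claim. So this is an output of type (i).
\QED

The formula $G$ is shorter than the computation it talks about. This is
possible because a computation can be checked a few cells at a time, and
for that reason the proof does not relativize.

\section{Two queries and the polynomial hierarchy}

We need two results from the literature. The first is a collapse to a
randomized class. It combines the theorem of \cite{FPS}, that
(\ref{two}) implies $\PH=\Stwo$, with Cai's theorem \cite{cai} that
$\Stwo\subseteq\ZNP$.

\begin{theo}\label{zpp} \cite{FPS,cai}
If $\PQ{1}=\PQ{2}$ then $\PH=\ZNP$.
\end{theo}

The second turns a hard function into a substitute for random strings.
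The basic result is due to Impagliazzo and Wigderson, and the form
stated here follows from the generator of Umans.

\begin{theo}\label{hit} \cite{IW,umans}
There are a constant $g$ and a polynomial time algorithm which, given
$1^m$ with $m\ge3$ and a truth table $y$, outputs a list $H(y,m)$ of
$m$-bit strings with the following property. If $y$ has no circuit of
size at most $m^g$, then every circuit with $m$ inputs and size at most
$m$ which accepts at least half of its inputs accepts some string in
$H(y,m)$.
\end{theo}

On the face of it these do not fit together. The function supplied by
Theorem \ref{winwin} is hard only for ordinary circuits, and the machine
supplied by Theorem \ref{zpp} has an oracle. But in case (b) of Lemma
\ref{dich} the oracle can be replaced by an ordinary circuit, and in
case (a) we do not need the machine. Since the machine never errs, we
can try it first without knowing which case holds.

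\begin{theo}\label{main}
The following are equivalent.
\begin{enumerate}
\item $\DP\subseteq\PQ{1}$.
\item $\PQ{1}=\PQ{2}$.
\item $\PH=\PQ{1}$.
\end{enumerate}
\end{theo}

\Proof
Clearly 3 implies 2, and 2 implies 1. Assume 1. By Lemma \ref{exists}
we can fix a one-query reversal. By Lemma \ref{pnp} we have
$\PNP=\PQ{1}$, so 2 holds and Theorem \ref{zpp} applies. We will show
that $\Sigma^p_2\subseteq\PNP$. This gives $\Sigma^p_2=\Pi^p_2$, and
hence $\PH=\PNP=\PQ{1}$.

Let $L\in\Sigma^p_2$. There are a polynomial $p$ and a polynomial time
function $F$, whose values are formulas, such that
\begin{equation}\label{L}
x\in L \quad\Longleftrightarrow\quad
F(x,u)\notin\SAT \mbox{ for some } u\in\{0,1\}^{p(|x|)}.
\end{equation}
Let $Z$ be a $\ZNP$ machine for $L$. Choose a polynomial $\ell\ge2$ in
$|x|$ which bounds the lengths of the formulas $F(x,u)$ and the running
time of $Z$. Then $Z$ uses at most $\ell$ random bits, and its queries
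have length at most $\ell$.

Let $c$ be the constant from Lemma \ref{dich}. Suppose for a moment that
case (b) of that lemma holds for $\ell$. Then we can fix the input $x$
in $Z$ and replace its oracle by a circuit of size at most $\ell^c$. The
result is an ordinary circuit $D_x$ which takes the random bits of $Z$
as input, and accepts if $Z$ gives an answer. Its size is bounded by a
polynomial in $|x|$ which depends only on $Z$, $\ell$ and $c$. Let
$m\ge\ell+1$ be such a polynomial. We regard $Z$ and $D_x$ as using $m$
random bits, of which they read the first $\ell$. Our algorithm will use
the number $m$, but will not need to find $D_x$.

On input $x$ the algorithm is as follows.
\begin{enumerate}
\item Run the algorithm of Theorem \ref{winwin} for the refutation
system ``$\psi$ is $\ell$-easy'', with $s=m^g$.
\item If it returns a formula $\psi$, ask the oracle whether
$\beta(F(x,u),\psi)\in\SAT$ for some $u\in\{0,1\}^{p(|x|)}$. Output the
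reply and halt.
\item Otherwise it returns a truth table $y$. Run $Z$ on $x$ once for
each string in $H(y,m)$, using that string as the random bits and
passing the queries to the oracle. If some run gives an answer, output
it and halt.
\item Otherwise ask the oracle whether $F(x,u)$ is $\ell$-refutable for
some $u\in\{0,1\}^{p(|x|)}$, and output the reply.
\end{enumerate}
The questions in steps 2 and 4 are $\NP$ questions, and the whole
computation takes polynomial time.

In step 2 the formula $\psi$ is unsatisfiable and not $\ell$-easy, that
is, it is $\ell$-hard. So the output is correct by Lemma \ref{plant} and
(\ref{L}). An output in step 3 is correct because $Z$ never gives a
wrong answer.

Suppose we reach step 4. If case (b) of Lemma \ref{dich} held for
$\ell$, then $D_x$ would be a circuit of size at most $m$ accepting at
least half of its inputs. Since $y$ has no circuit of size at most
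$m^g$, by Theorem \ref{hit} some string in $H(y,m)$ would be accepted by
$D_x$, and we would have halted in step 3. So case (a) holds. Therefore
each formula $F(x,u)$ is unsatisfiable if and only if it is
$\ell$-refutable, and the output is correct by (\ref{L}).
\QED

Condition 1 follows if one query can simulate two queries asked in
parallel, so the theorem covers that form of the problem as well.

\begin{cor}
Suppose $\PQ{1}=\PQ{2}$. Then $\coNP\subseteq\NP/1$, and for every $k$
some language in $\NP$ does not have circuits of size $O(n^k)$.
\end{cor}

\Proof
By Theorem \ref{main}, $\PH=\DP$. Buhrman, Chang and Fortnow \cite{BCF}
proved that this is equivalent to $\coNP\subseteq\NP/1$.

Kannan \cite{kannan} proved that for every $k$ some language in
$\Sigma^p_2$ does not have circuits of size $O(n^k)$. This language is
in $\DP$, so it is the difference of two $\NP$ languages, and these
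cannot both have circuits of that size.
\QED

The oracle of \cite{BF} shows that the bit of advice cannot be removed
by an argument which relativizes. We do not know whether Theorem
\ref{main} itself holds relative to every oracle.

\section{The Boolean hierarchy and small circuits}

In the proof of Theorem \ref{main}, the restriction to one query served
to give us the machine $Z$ and the dichotomy of Lemma \ref{dich}. If
$\SAT$ has small circuits at every length, then we can do without it.

\begin{theo}
Suppose $\NP\subseteq\Ppoly$. Then $\DP=\coDP$ if and only if
$\PH=\DP$.
\end{theo}

\Proof
If $\PH=\DP$ then $\DP$ is closed under complement. Conversely, suppose
$\DP=\coDP$. By Lemma \ref{exists} there is a reversal, and by Lemma
\ref{pnp} we have $\PNP=\DP$. So again it is enough to show that every
$L\in\Sigma^p_2$ is in $\PNP$.

K\"obler and Watanabe \cite{KW} proved that $\NP\subseteq\Ppoly$ implies
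$\PH=\ZNP$. Let $Z$ be a $\ZNP$ machine for $L$. Choose $c$ so that, for
every $\ell\ge2$, some circuit of size at most $\ell^c$ decides $\SAT$
on all inputs of length at most $\ell$. Define $F$, $\ell$, $D_x$ and
$m$ as in the proof of Theorem \ref{main}, and run steps 1 to 3 of the
algorithm given there. Step 2 relies only on Lemma \ref{plant}, which
holds for any reversal. The circuit $D_x$ now exists for every $x$, so
by Theorem \ref{hit} step 3 always produces an answer if it is reached.
Hence these steps decide $L$.
\QED

We have not been able to extend this to a collapse of the Boolean
hierarchy at a higher level. There the easy-hard argument plants a
sequence of formulas, and each must be short enough to be covered by the
hardness of the ones before it. The formulas produced by Theorem
\ref{winwin} grow in the opposite direction.

\end{document}
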